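\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\l{\ell}\def\e{\varepsilon}
\def\cS{\mathcal S}\def\cE{\mathcal E}\def\cF{\mathcal F}

\begin{document}
\title{Correlation Functions for the Coalescence of Geodesics\\ in Exponential Last Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In last passage percolation on $\Z^2$ with i.i.d.\ exponential weights, consider the geodesics from the horizontal axis to $(n,n)$. Call $b$ a boundary point at height $r$ if the geodesics from $b$ and $b+1$ have not met below that height. We determine all correlation functions of the boundary points up to constants. Points $b_1<\dots<b_q$ within a small multiple of $r^{2/3}$ of the origin are all boundary points with probability of order
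$$(1-r/n)^{q(q+1)/6}\;r^{-q(q+3)/6}\prod_{i<j}(b_j-b_i)^{1/2}.$$
This holds down to the lattice scale, for heights up to a constant distance from the endpoint, and for $n=\infty$. The case $q=1$, $n\gg r$ corresponds to the coalescence estimates of Basu, Sarkar and Sly and of Zhang. As a consequence we find, for every $m$, the order of the probability that $m$ given geodesics are still pairwise disjoint at height $r$.
\end{abstract}

\tableofcontents

\section{Introduction}
Exponential last passage percolation is one of the few planar growth models for which the Kardar--Parisi--Zhang exponents are known. Over a distance $n$ the passage time fluctuates by $n^{1/3}$ and the geodesic wanders by $n^{2/3}$. Geodesics with a common target form a tree, and the second exponent suggests that two branches starting $k^{2/3}$ apart merge after a distance of order $k$.

For two geodesics this is well understood. After work of Pimentel \cite{P}, Basu, Sarkar and Sly \cite{BSS} showed that two such semi-infinite geodesics stay apart for a distance $Rk$ with probability of order $R^{-2/3}$. For geodesics to a distant point they obtained an upper bound $R^{-c}$. L.~Zhang \cite{Z} improved this to the order $R^{-2/3}$, as long as the distance is at most half of the way to the target; see also \cite{SS,BBS}. In the directed landscape, the coalescence of two geodesics was recently expressed through height covariances by R.~Zhang \cite{RZ}, who also found the asymptotics of the tail, and by Gu, Quastel and Xian \cite{GQX}.

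Less is available for several geodesics. Krishnan, Rassoul-Agha and Sepp\"al\"ainen \cite{KRS} proved, for general weights, that the first coalescence among three neighbouring geodesics has finite mean. The exponent $(m^2-1)/2$ for $m$ disjoint geodesics between two short intervals is due to Hammond \cite{H} (upper bound, Brownian model) and to Dauvergne and Syed \cite{DS} (lower bound, directed landscape). Disjoint geodesics out of a single point of the landscape were studied by Dauvergne \cite{D}. In this paper we prove one two-sided estimate on the lattice which covers any number of geodesics, arbitrary spacings between them, and coalescence anywhere on the way to the target.

\subsection{Model definition and main results}
Attach i.i.d.\ $\mathrm{Exp}(1)$ weights to the vertices of $\Z^2$. The vertex $(x,t)$ lies in column $x$ and row $t$. The weight of an up-right path is the sum of the weights of its vertices. The largest weight of a path between two points is their passage time, and the maximiser is the geodesic. Let $\Gamma^n_x$ be the geodesic from $(x,0)$ to $\mathbf n=(n,n)$, and let $\Gamma^\infty_x$ be the semi-infinite geodesic from $(x,0)$ in the direction $(1,1)$.

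Adapting a term from \cite{BSS}, call $b$ an \emph{$r$-boundary point} if $\Gamma^n_b$ and $\Gamma^n_{b+1}$ have no common vertex below row $r$. These geodesics are ordered and never separate after meeting. Hence $\Gamma^n_x$ and $\Gamma^n_{x'}$ are disjoint below row $r$ exactly when $[x,x')$ contains an $r$-boundary point.

\subsubsection{Finite geodesics}
In our three theorems, $\asymp$ denotes equality up to positive factors that depend only on $q$ or $m$.

\begin{maintheorem}\label{t:1}
For each $q\ge1$ there is $R_0$ such that for all $k\ge1$, $r\ge R_0k$, $r+R_0\le n\le\infty$ and all integers $0\le b_1<\dots<b_q\le k^{2/3}$,
$$\P(b_1,\dots,b_q\text{ are $r$-boundary points})\asymp\Big(1-\frac rn\Big)^{q(q+1)/6}r^{-2q/3}\prod_{i<j}\Big(\frac{b_j-b_i}{r^{2/3}}\Big)^{1/2}.$$
\end{maintheorem}

So boundary points repel each other at all scales, like a log-gas at inverse temperature $1/2$. In terms of the geodesics themselves the result reads as follows.

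\begin{maintheorem}\label{t:2}
For each $m\ge2$ there is $R_0$ such that the following holds for $k\ge1$, $R\ge R_0$, $r=Rk$ and $r+R_0\le n\le\infty$.
\begin{enumerate}
\item[(a)] For integers $0\le x_1<\dots<x_m\le k^{2/3}$, the probability that $\Gamma^n_{x_1},\dots,\Gamma^n_{x_m}$ are pairwise disjoint below row $r$ is
$$\asymp\Big(1-\frac rn\Big)^{m(m-1)/6}\prod_{i=1}^{m-1}\Big(\frac{x_{i+1}-x_i}{r^{2/3}}\Big)^{1/2}\prod_{i<j}\Big(\frac{x_j-x_i}{r^{2/3}}\Big)^{1/2}.$$
\item[(b)] If $k^{2/3}\ge m-1$, the probability that some $m$ of the geodesics $\Gamma^n_x$, $0\le x\le k^{2/3}$, are pairwise disjoint below row $Rk$ is
$\asymp R^{-(m-1)(m+2)/6}(1-Rk/n)^{m(m-1)/6}$.
\end{enumerate}
\end{maintheorem}

For $m=2$, part (b) concerns the event of \cite[Theorem 1]{BSS}, reflected in the diagonal. Its probability is of order $R^{-2/3}(1-Rk/n)^{1/3}$, which extends \cite{Z} to the second half of the way. When $k$ and $n-r$ are bounded, part (b) gives $n^{-(m^2-1)/3}$, a lattice counterpart of the exponent in \cite{H,DS}.

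\subsubsection{Semi-infinite geodesics}
For $n=\infty$ no restriction on the points is needed.

\begin{maintheorem}\label{t:3}
Let $n=\infty$. For all $r\ge1$ and all integers $b_1<\dots<b_q$,
$$\P(b_1,\dots,b_q\text{ are $r$-boundary points})\asymp h_r(b):=r^{-2q/3}\prod_{i<j}\Big(1\wedge\frac{b_j-b_i}{r^{2/3}}\Big)^{1/2}.$$
\end{maintheorem}

We do not identify asymptotic constants, and we treat only exponential weights and the diagonal direction.

\subsection{Inputs from integrable probability}
Let $T_{s,t}(x,y)$ be the passage time from $(x,s)$ to $(y,t-1)$, equal to $-\infty$ if $y<x$. We say that such a path \emph{enters row $t$ at $y$}. Put $T_t=T_{0,t}$ and $T_{s,t}f(x)=\max_y(T_{s,t}(x,y)+f(y))$. The \emph{centred weight} of a path is its weight minus twice its number of vertices. For a general array $\omega=(\omega_\l(y))$, with $\l$ the row, we write $\omega[u\to v]$ for passage times. A \emph{row of rate $\rho$} is an i.i.d.\ sequence of exponential variables of mean $1/\rho$.

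We use the following known facts. The number $(\sqrt N+\sqrt{N'})^2$ is called the \emph{typical} passage time across an $N\times N'$ rectangle.
\begin{enumerate}
\item[(I1)] For $N'\ge N$, the passage time exceeds its typical value by $tN'^{1/2}N^{-1/6}$ with probability at most $Ce^{-ct}$ \cite{LR}.
\item[(I2)] Take two horizontal segments of length $N^{2/3}$, $N$ rows apart, joined by a line of slope in $[\frac12,2]$. For large $t$, the following holds with probability at least $1-Ce^{-ct}$. All passage times between the segments are within $tN^{1/3}$ of their typical values, and every path between them that strays $tN^{2/3}$ from the line falls short of the typical value by $ct^2N^{1/3}$ (\cite{BSiS}, \cite[Section 4]{BGZ}).
\item[(I3)] A finite or semi-infinite geodesic with slope in $[\frac12,2]$ enters the $N$th row above its starting point within $tN^{2/3}$ of the straight line, with probability at least $1-Ce^{-ct}$ (\cite[Theorem 3 and Corollary 2.4]{BSS}; see also \cite{BBB}).
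\item[(I4)] Given $H$, take a parallelogram of height $N$ and width $HN^{2/3}$ with sides parallel to $(1,1)$. With probability bounded below as $N\to\infty$, all paths inside it from bottom to top have centred weight less than $-HN^{1/3}$ (\cite[Lemma 8.3]{BSiS}, \cite[Section 4]{BGZ}).
\item[(I5)] Take independent rows of rates $1>\rho_1>\dots>\rho_L>0$ and a column $u$. Put
$$B^j(y)=\lim_{z\to\infty}\Big(\omega[(y,1)\to(z,j)]-\sum_{y'=u}^z\omega_j(y')\Big),\qquad \nabla B^j(y)=B^j(y)-B^j(y+1).$$
Then $(\nabla B^j)_j$ has the joint law of the increments along a row of the Busemann functions in the directions $(\rho_j^2,(1-\rho_j)^2)$ \cite{FS}. In particular $\nabla B^j$ is a row of rate $\rho_j$ and is nondecreasing in $j$. A subfamily has the law given by the same construction with fewer rows. For an independent environment, $(\nabla T_rB^j)_j$ has the same law as $(\nabla B^j)_j$.
\item[(I6)] The RSK correspondence, applied to rows $0,\dots,N-1$ leftwards from a column $z_+$, produces nonnegative \emph{lines} $\lambda_1,\dots,\lambda_N$. They vanish at $z_++1$ and interlace: $\lambda_{\l+1}(y)\le\lambda_\l(y+1)\le\lambda_\l(y)$. Given $\lambda(y)$, the values to the right of $y$ are uniformly distributed under these constraints. With $\omega_\l=\nabla\lambda_\l$, we have $T_N(y,z)=\omega[(y,1)\to(z,N)]$ for all $y\le z\le z_+$ \cite{O,DNV2}. For two rows of different rates, the joint law of all bottom-to-top passage times is symmetric in the two rates \cite{BEMSS}.
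\item[(I7)] As functions of $\zeta=2^{-5/3}N^{-2/3}(z_+-y-N)$, the lines $2^{-4/3}N^{-1/3}(\lambda_\l(y)-2N-2(z_+-y))$ converge in law, uniformly on compact sets, to the parabolic Airy line ensemble \cite{DNV1}. This ensemble is strictly ordered, is stationary after adding $\zeta^2$, and is locally absolutely continuous with respect to independent Brownian motions \cite{CH}. Its last passage value from line $L$ at time $0$ to line $1$ at time $\zeta>0$ is $2\sqrt{2L\zeta}+o(\sqrt L)$ in probability \cite[Theorem 6.3]{DOV}.
\end{enumerate}
Summing (I2) over segments with $|y|\le N/4$ and (I1) over the other $y$ gives, for $W\ge1$,
\begin{equation}\label{e:far}
\P\Big(T_N(0,N+y)-4N-2y\ge-c\min(y^2/N,|y|)\text{ for some }|y|\ge WN^{2/3}\Big)\le Ce^{-c\sqrt W}.
\end{equation}
An exponential martingale shows that the sums $\Sigma_k$ of the first $k$ terms of a row of rate $\rho\in[\frac14,\frac34]$ satisfy
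\begin{equation}\label{e:rw}
\P\big(|\Sigma_k-k/\rho|>t(N^{1/3}+kN^{-1/3})\text{ for some }k\big)\le Ce^{-ct}.
\end{equation}
Together with Donsker's theorem, it also shows that for each fixed $t>0$ this probability is bounded away from $1$ as $N\to\infty$.

\subsection{Outline of the proof of Theorem \ref{t:1}}
We compare the target $\mathbf n$ with the boundary condition $\max_j(B^j+g_j)$, where $g$ has Lebesgue measure. By (I5) this measure is invariant, so the mass of the event that the maximising index changes at each $b_i$ involves only $q+1$ rows. We show that this mass is a Vandermonde determinant in the rates times a symmetric log-convex function. That gives its exact dependence on $r$. The dependence on $b$ comes from splitting $b$ at its largest gap.

The comparison holds outside exceptional events. These must be small relative to the event under study, which is itself polynomially rare. We achieve this by an induction over scales in the spirit of Kesten's separation of arms \cite{K}. The same induction treats the branching near $\mathbf n$. For the lower bound, the two ends are joined by resampling RSK lines.

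Several ingredients are borrowed. Replacing a strip by finitely many RSK lines follows \cite{DOV,SV}, and the use of the Gibbs property for disjoint geodesics goes back to \cite{H}. Maxima of jointly stationary profiles appear in the study of shocks \cite{DuS}, and a Vandermonde factor of a similar kind appears in the TASEP speed process \cite{AAV}. The barrier in the last step is the one used in \cite{BSS}.

\subsection{Notations}
Throughout, $m=q+1$, $K=b_q-b_1+1$, and $S=\bigcup_i\{b_i,b_i+1\}$ is the set of \emph{sources}. We write $w=r^{2/3}$, $\gamma=q(q+3)/6$, $\gamma'=q(q+1)/6$, $\sigma=(1-r/n)^{\gamma'}$ and $h_r=h_r(b)$. For $r'\le r$ we have $r^{-\gamma}\le h_r\le h_{r'}\le(r/r')^\gamma h_r$.

Constants never depend on $b$, $r$ or $n$. We take $r$ large in terms of all constants, and we omit integer parts. A quantity is \emph{negligible} if it is $O(r^{-p})$ for every $p$. Since $h_r\sigma$ is at least a power of $1/r$, we drop additive negligible terms. The parameters $t,W\ge1$ never exceed a fixed power of $\log r$, except in the proof of Lemma \ref{l:p}.

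A \emph{profile} is a function $f:\Z\to[-\infty,\infty)$. The \emph{exit} of $x$ is the maximiser of $T_r(x,\cdot)+f$, which is almost surely unique. Let $D_r(f)$ be the event that $b_i$ and $b_i+1$ have different exits for each $i$. Let $D^W_r(f)$ be the event that, in addition, the exit of each source $x$ is within $Ww$ of $x+r$. Let $f^n_r(y)$ be the passage time from $(y,r)$ to $\mathbf n$, or the Busemann function if $n=\infty$. The event in Theorem \ref{t:1} is $D_r(f^n_r)$. A profile is \emph{$t$-tame} if for every source $x$ the value $f(x+r)$ is finite and
$$f(x+r+y)-f(x+r)+2y\le t(r^{1/3}+|y|r^{-1/3})\quad\text{for all }y.$$

Given rows $\omega_1,\dots,\omega_L$ and \emph{terminal values} $G_\l(u)$ in a column $u$, the optimal values to the left of $u$ satisfy
\begin{equation}\label{e:rec}
G_\l(y)=\omega_\l(y)+\max\{G_\l(y+1),G_{\l+1}(y)\},\qquad G_{L+1}=-\infty.
\end{equation}
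There is a \emph{jump} at $(y,\l)$ if the second term is the larger.

\subsection{Organisation of the paper}
Section \ref{s:reg} controls exceptional events. In Section \ref{s:main} we state five propositions and deduce the theorems from them. The propositions are proved in Sections \ref{s:exact}--\ref{s:glue}.

\section{Path regularity on a rare event}\label{s:reg}
We summarise the irregularity of the first $r$ rows in one random variable $X$. Then we show that $X$ keeps an exponential tail on $D_r(f)$.

Put $r_l=8^{-l}r$ and $l_*=\lfloor\frac12\log_8r\rfloor$. If a path from a source $x$ enters row $r_l$ at $x+r_l+z_lr_l^{2/3}$, we call $z_l$ its $l$th coordinate. For $1\le l\le l_*$ consider the passage from coordinate $z_l$ to coordinate $z_{l-1}$, and write $N=7r_l$ and $p=(4z_{l-1}-z_l)r_l^{2/3}$. Let $X_l\ge1$ be the least number such that, for all sources and all $|z_l|,|z_{l-1}|\le r^{1/100}$,
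\begin{itemize}
\item the passage time is within $X_l(1+|z_l|+|z_{l-1}|)r_l^{1/3}$ of $4N+2p-p^2/4N$, and
\item the geodesic stays within $X_l(1+|z_l|+|z_{l-1}|)r_l^{2/3}$ of the diagonal through $(x,0)$.
\end{itemize}
The variable $X_l$ depends only on the rows in $[r_l,r_{l-1})$. By (I2) and a union bound over pairs of segments, $\P(X_l>s)\le Ce^{-cs}$. Define
$$X=\max_l(3/4)^lX_l,\qquad \bar T_x(z)=r^{-1/3}\big(T_r(x,x+r+zw)-2zw\big).$$
We reset $X$ to $\infty$ in three cases: if $X>\log^2r$; if a geodesic from a source with $|z_0|\le r^{1/200}$ has some $|z_l|>r^{1/100}$; or if $\bar T_x(z)+r^{1/400}|z|\ge\bar T_x(0)$ for a source $x$ and some $|z|>r^{1/200}$. By (I3) and \eqref{e:far}, $\P(X=\infty)$ is negligible.

\begin{lemma}\label{l:reg}
There is $C_1$ such that the following hold for every source $x$.
\begin{enumerate}
\item[(i)] If $\bar T_x(z)+t(1+|z|)\ge\bar T_x(0)$, then $|z|\le C_1(t+X)$. In particular, for every $t$-tame profile the exit of $x$ is within $C_1(t+X)w$ of $x+r$.
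\item[(ii)] A geodesic from $x$ with $|z_0|\le t$ stays within $C_1(t+X)^2w$ of the diagonal through $(x,0)$.
\item[(iii)] $\bar T_x(z)+t|z|\le\bar T_x(z')+C_1(t+X)^2$ for all $z$ and all $|z'|\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X<\infty$ and consider a geodesic with $|z_0|\le r^{1/200}$. For $1\le l<l_*$, the coordinate $z_l$ maximises a sum of two passage times. The sum of their parabolic approximations is largest at $z^*=\frac49z_{l-1}+\frac29z_{l+1}$. Hence $(z_l-z^*)^2\le C(X_l+X_{l+1})(1+|z_{l-1}|+|z_l|+|z_{l+1}|)$, and the AM--GM inequality gives
\begin{equation}\label{e:z}
|z_l|\le\tfrac12|z_{l-1}|+\tfrac14|z_{l+1}|+C_0(X_l+X_{l+1}).
\end{equation}
Under the hypothesis of (i), compare the geodesic to $z_0=z$ with the path that follows it to row $r_1$ and then goes to coordinate $0$. This gives $z_0^2-\frac12z_0z_1\le C(t+X_1)(1+|z_0|+|z_1|)$, so $|z_0|\le\frac35|z_1|+C(t+X_1)$. The last inequality also holds under the hypothesis of (ii).

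Let $Z=\max_l(3/4)^l|z_l|$. The term $l=l_*$ is at most $1$, and every other term is at most $\frac45Z+C(t+X)$. Thus $Z\le C(t+X)$, which proves (i). Part (ii) follows from the definition of $X_l$, because $r_l^{2/3}=4^{-l}w$ and the part of the path below row $r_{l_*}$ has diameter $O(\sqrt r)$. For (iii) it is enough, by (i), to treat $|z|\le C(t+X)$. Then follow the geodesic to $z$ as far as row $r_1$, and go from there to $z'$.
\end{proof}

\subsection{Regularity in the absence of coalescence}
For a constant $M$ put
$$F_b(r)=\sup_f\P(D^M_r(f)),\qquad \Lambda(r)=\Lambda_b(r)=1\vee\max_{r'\le r}\frac{F_b(r')}{h_{r'}},$$
where the supremum is over deterministic profiles. Note that $\Lambda(r)\le r^\gamma$ is finite.

\begin{lemma}\label{l:K}
If $M$ is large enough, then for every deterministic $f$ and every $s\ge0$,
$$\P(D^W_r(f),\,X\ge s)\le CW^Ce^{-cs}\Lambda(r)h_r.$$
\end{lemma}

\begin{proof}
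Since $X\ge\frac34$, we may take $s\ge\frac34$. Assume $X<\infty$. Let $Z_l$ be the largest value of $|z_l|$ among the geodesics from the sources to their exits, and put
$$Z'_l=Z_l-W(2/3)^l-r^{1/100}2^{l-l_*}-(M-2).$$
Then $Z'_0\le0$ and $Z'_{l_*}\le0$, and \eqref{e:z} gives
$Z'_l\le\frac12Z'_{l-1}+\frac14Z'_{l+1}+C_0(X_l+X_{l+1})-\frac14(M-2)$.
If $Z'$ is nonpositive at $i$ and at $l$ and positive in between, summing these inequalities yields
\begin{equation}\label{e:run}
2C_0\sum_{i<j\le l}X_j\ge\tfrac14(M-2)(l-i-1).
\end{equation}

If $X\ge s$, then $X_k\ge(4/3)^ks$ for some $k$. Put $k'=\min(k+\lceil\log_{3/2}W\rceil,l_*)$, and let $l\ge k'$ be the first index with $Z'_l\le0$. Then either $l=k'$, or \eqref{e:run} holds for some $i<k'$. These conditions on the $X_j$ define an event $\mathcal B_{k,l}$ which does not depend on the rows below $r_l$. For $M$ large, Chernoff's bound and the Cauchy--Schwarz inequality give
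$$\P(\mathcal B_{k,l})\le Ce^{-c(4/3)^ks}\,8^{-(4\gamma+1)(l-k')}.$$

Now condition on the rows from $r_l$ upwards. If $l\le l_*/2$, then $Z_l\le M$, so $D^M_{r_l}(T_{r_l,r}f)$ occurs. This has conditional probability at most $F_b(r_l)\le8^{\gamma l}\Lambda(r)h_r$. If $l>l_*/2$, we use the trivial bound $1\le r^\gamma h_r\le C8^{4\gamma l}h_r$. So the probability in the lemma is at most $C\Lambda(r)h_r\sum_k\sum_{l\ge k'}8^{4\gamma l}\P(\mathcal B_{k,l})$, which gives the claim.
\end{proof}

We fix one $M$ that works for all sets of at most $q+1$ points. The proof used only one property of the event: when its geodesics have $|z_l|\le M$, an event of the same kind occurs at level $r_l$. We shall apply it to two other events with this property. Also, $X_l$ may be replaced by its maximum over finitely many environments, provided different rows remain independent.

Splitting according to the integer part of $X$ and using Lemma \ref{l:reg}(i), we obtain the following.

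\begin{corollary}\label{c:T}
If $f$ is deterministic and $t$-tame, then $\P(D_r(f),X\ge s)\le Ct^Ce^{-cs}\Lambda(r)h_r$.
\end{corollary}

\begin{lemma}\label{l:tame}
The profile $f^\infty_r$ is $t$-tame with probability at least $1-Ce^{-ct}$. Given $A$, the same holds for $f=T_{r,r+N}\psi$ if $S\subset[-Aw,Aw]$, $N\ge r/A$, and $\psi\not\equiv-\infty$ is finite only within $AN^{2/3}$ of $r+N$.
\end{lemma}

\begin{proof}
The first claim is \eqref{e:rw}. For the second, let $y_0=x+r$ and $T=T_{r,r+N}$. Then $f(y)-f(y_0)\le\max_z(T(y,z)-T(y_0,z))$, where $z$ ranges over the support of $\psi$. By (I3), except with probability $Ce^{-ct}$, the semi-infinite geodesics from $(y_0,r)$ in the directions $(1\pm tN^{-1/3},1)$ pass on either side of this support. Let $B^\pm$ be their Busemann functions on row $r$. Crossing of paths gives $T(y,z)-T(y_0,z)\le B^\pm(y)-B^\pm(y_0)$ for $\pm(y-y_0)>0$. The increments $\nabla B^\pm$ have mean $2+O(tr^{-1/3})$, so \eqref{e:rw} shows that $f$ is $Ct$-tame with the required probability.
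\end{proof}

\subsection{Distant groups of sources}
Write $P_r(b)=\P(D_r(f^\infty_r))$.

\begin{lemma}\label{l:dec}
Given $\e>0$ there is $G\ge1$ such that, if $b=b'\cup b''$ and $\min b''-\max b'\ge Gw$, then
$$F_b(r)\le F_{b'}(r)F_{b''}(r)+\e\Lambda_b(r)h_r,\qquad P_r(b)\ge P_r(b')P_r(b'')-\e\Lambda_{b'}(r)\Lambda_{b''}(r)h_r.$$
\end{lemma}

\begin{proof}
Note that $h_r(b)=h_r(b')h_r(b'')$. Cut the plane along the diagonal through the midpoint of the gap. Using an independent copy of the environment $\xi$, form independent environments $\xi'$ and $\xi''$ which agree with $\xi$ on the left and on the right of the cut respectively. Define $X$ by taking maxima over all three environments.

Suppose that $X\le s$ and that $G$ is large in terms of $s$ and $W$. Consider a geodesic from a source of $b'$ to a point within $Ww$ of $x+r$, where $x$ is any source of $b'$. By Lemma \ref{l:reg}(ii) and the ordering of geodesics, it stays to the left of the cut, both in $\xi$ and in $\xi'$. So its weight is the same in the two environments. The same holds for $b''$ and $\xi''$.

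Take $W=M$. On $D^M_r(f)\cap\{X\le s\}$ the corresponding events occur for $b'$ in $\xi'$ and for $b''$ in $\xi''$, with $f$ restricted to the respective windows. Lemma \ref{l:K} with $s$ large gives the first inequality.

For the second, split the increments of $f^\infty_r$ in the same way into two independent profiles. Suppose that the two independent events, for $b'$ and for $b''$, occur. If $X\le s$ and all three profiles are $s$-tame, then Lemma \ref{l:reg}(i) places all exits in windows with $W=2C_1s$, and $D_r(f^\infty_r)$ occurs in $\xi$. Lemma \ref{l:K} and Corollary \ref{c:T} hold for the intersection of the two independent events, with $F_{b'}F_{b''}$ in place of $F_b$. With Lemma \ref{l:tame}, they bound the remaining probability by $Ce^{-cs}\Lambda_{b'}\Lambda_{b''}h_r$.
\end{proof}

\section{Coalescence of many geodesics}\label{s:main}
For $m$ rates $\rho_1>\dots>\rho_m$ and $B^j$ as in (I5), define
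$$V(b,\rho)=\E\prod_{i=1}^q\big(\nabla B^{m+1-i}(b_i)-\nabla B^{m-i}(b_i)\big).$$
Let $\rho(\theta)_\l=\frac12+\theta(\frac{m+1}2-\l)$ and $v_r=r^{-q/3}V(b,\rho(r^{-1/3}))$. In the next three propositions $A$ is fixed and $K\le Aw$. Constants may depend on $A$, and we may translate $b$ so that $b_1=0$.

\begin{proposition}\label{p:exact}
There is a nondecreasing log-convex function $u_b:[0,1/m)\to(0,\infty)$, depending only on the spacings of $b$, such that $v_r\asymp u_b(r^{-1/3})h_r$. Moreover, $V(b,\rho)\le Cr^{q/3}v_r$ whenever $|\rho_\l-\frac12|\le\frac1{10}r^{-1/3}$ for all $\l$.
\end{proposition}

\begin{proposition}\label{p:v}
We have $v_r\le C\Lambda(r)h_r$.
\end{proposition}

\begin{proposition}\label{p:up}
Given $W$ and $\e$, there is $C$ such that $\sup_f\P(D^W_{2r}(f))\le Cv_r+\e\Lambda(r)h_r$.
\end{proposition}

These already give an upper bound that is uniform over boundary conditions.

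\begin{lemma}\label{l:Lam}
$\Lambda_b(r)$ is bounded by a constant depending only on $q$.
\end{lemma}

\begin{proof}
We use induction on $q$. Take $G$ from Lemma \ref{l:dec} with $\e=\frac12$, and let $r_0$ be a large constant. Put
\begin{equation}\label{e:rbar}
\bar r=r_0\vee\max_i\big((b_{i+1}-b_i)/G\big)^{3/2},
\end{equation}
with $\bar r=r_0$ if $q=1$. For $r_0<r\le\bar r$, splitting $b$ at its largest gap gives $F_b(r)\le(C+\frac12\Lambda(r))h_r$. Hence $\Lambda(\bar r)\le C$.

We have $K\le A(\bar r/16)^{2/3}$ with $A=A(q,G)$. Proposition \ref{p:v} at level $\bar r/2$ and the monotonicity of $u_b$ give $v_r\le Ch_r$ for all $r\ge\bar r/2$. Proposition \ref{p:up} with $W=M$ and small $\e$ now gives $F_b(r)\le(C+\frac12\Lambda(r))h_r$ for all $r\ge\bar r$ as well. As $\Lambda(r)$ is finite, the lemma follows.
\end{proof}

The proofs of the last two propositions use Lemma \ref{l:Lam}. The first describes the tree near $\mathbf n$, after a rotation by $180^\circ$. Take $0$ as the only source and fix $d$. For $r\ge d$, let $\cS^W_r$ be the event that the geodesics from $0$ which enter row $r$ within $Ww$ of column $r$ enter row $d$ in at least $m$ different columns.

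\begin{proposition}\label{p:star}
There are $d_0,W_0$ such that for $d_0\le d\le r$,
$$\P(\cS^W_r,X\ge s)\le CW^Ce^{-cs}(d/r)^{\gamma'},\qquad\P(\cS^{W_0}_r)\ge c(d/r)^{\gamma'}.$$
\end{proposition}

\begin{proposition}\label{p:glue}
For each $c_0>0$, the lower bound of Theorem \ref{t:1} holds for all $b$ with $u_b(0)\ge c_0$. The constants, including $R_0$, depend only on $q$ and $c_0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:3}: upper bounds]
For $2r\le n\le\infty$, condition on $f^n_r$ and apply Corollary \ref{c:T} with Lemmas \ref{l:tame} and \ref{l:Lam}.

Let $n<2r$. Rotate the rows from $r/2$ to $n$ so that $\mathbf n$ becomes the origin, and put $d=n-r+1$. Let $X^\circ$ be the variable $X$ of the rotated rows, and let $X$ refer to the rows below $r/2$. Suppose that $X^\circ\in[i,i+1)$ and $X\in[j,j+1)$. By Lemma \ref{l:reg}(iii), the profile $f^n_{r/2}$ is $C(1+i)^2$-tame. So the exits in row $r/2$ lie in a window of size $W=C(1+i+j)^2$.

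The sources have at least $m$ different exits in row $r$. Hence our event implies both $D_{r/2}(f^n_{r/2})$ and the event $\cS^W$ for the rotated rows. Condition on the rotated rows, and apply Corollary \ref{c:T} and then Proposition \ref{p:star}. The probability is at most $\sum_{i,j}C(1+i+j)^Ce^{-c(i+j)}\sigma h_r\le C\sigma h_r$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:3}: lower bounds]
We again use induction on $q$. Define $\bar r$ by \eqref{e:rbar}, now with $G$ so large that Lemma \ref{l:dec} and the induction hypothesis give $P_r(b)\ge ch_r$ for $r_0<r\le\bar r$. We claim that $u_b(0)\ge c$. If $\bar r=r_0$ this is clear, since there are only finitely many possible spacings.

Otherwise, Lemmas \ref{l:reg}(i) and \ref{l:tame} and Corollary \ref{c:T} give a constant $W$ with $\sup_f\P(D^W_{\bar r}(f))\ge ch_{\bar r}/2$. Proposition \ref{p:up} then yields $u_b(\theta)\ge c$ for $\theta=(\bar r/2)^{-1/3}$. Proposition \ref{p:v} at level $\bar r/16$ yields $u_b(2\theta)\le C$. By log-convexity, $u_b(0)\ge u_b(\theta)^2/u_b(2\theta)\ge c$.

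Proposition \ref{p:glue} now gives Theorem \ref{t:1}. In particular $P_r(b)\ge ch_r$ for $r\ge R_0K^{3/2}$. Since $K^{3/2}\le C\bar r$ and $P_r(b)$ decreases in $r$, the bound extends to all $r\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Let $N_i$ be the number of boundary points in $[x_i,x_{i+1})$, and let $N=\prod_{i<m}N_i$. The event in (a) is $\{N\ge1\}$. For $b_i\in[x_i,x_{i+1})$ and $i<j$ we have $b_j-b_i\le x_{j+1}-x_i$. The reverse inequality holds up to a factor $4$ when each $b_i+\frac12$ lies in the middle half of $[x_i,x_{i+1}]$. So by Theorem \ref{t:1}, $\E N$ has the order stated in (a).

In the expansion of $\E N^2$, each additional boundary point has at most $w$ positions and contributes a factor of at most $C/w$. Hence $\E N^2\le C\,\E N$, and the second moment inequality gives (a). The lower bound in (b) is (a) for evenly spaced points. The upper bound is Theorem \ref{t:1} with $q=m-1$, summed over $b$.
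\end{proof}

\section{An exact computation with Busemann functions}\label{s:exact}
For $g\in\R^m$, the \emph{colour} of a column $x$ is the index $j$ maximising $B^j(x)+g_j$. Equivalently, give a bonus $g_j$ to paths that go to infinity in row $j$. The colour of any vertex is then the row in which its optimal path ends. Colours are nonincreasing in $x$.

Let $\mathcal P_g$ be the event that, for each $i$, the column $b_i$ has colour $m+1-i$ and $b_i+1$ has colour $m-i$. Since $B^{j+1}-B^j$ is nonincreasing, $\mathcal P_g$ holds exactly when each difference $g_{j+1}-g_j$ lies in a certain interval of length $\nabla B^{j+1}(b_{m-j})-\nabla B^j(b_{m-j})$. Integrating over $g$ with $g_1=0$ gives
\begin{equation}\label{e:V}
V(b,\rho)=\int\P(\mathcal P_g)\,dg.
\end{equation}
The integral does not change if random constants are added to the $B^j$.

Say that the rows \emph{survive} from $g_1>\dots>g_m$ at column $u$ if the functions $G_\l(y)=g_\l-\sum_{u\le y'<y}\omega_\l(y')$ satisfy $G_\l(y+1)>G_{\l+1}(y)$ for all $y\ge u$ and $\l<m$. Write $\Delta(g)=\prod_{i<j}(g_i-g_j)$. The probability of survival is
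\begin{equation}\label{e:pi}
\pi(g)=e^{-\rho\cdot g}\det(e^{\rho_ig_j})=C_m\Delta(\rho)\Delta(g)\int_{\mathrm U(m)}e^{\rho\cdot(\mathrm{diag}(OgO^*)-g)}\,dO.
\end{equation}
Indeed, the middle expression is bounded and tends to $1$ as the spacings grow. Integrating the determinant column by column shows that it is harmonic for the killed walk, which proves the first equality. The second is the Harish-Chandra--Itzykson--Zuber formula. Its exponent lies between $-C(\rho_1-\rho_m)(g_1-g_m)$ and $0$. So $\pi(g)\le C\Delta(\rho)\Delta(g)$, with a matching lower bound when $(\rho_1-\rho_m)(g_1-g_m)$ is bounded.

\subsection{Proof of Proposition \ref{p:exact}}
Take $u=b_q+1$ in (I5). On $\mathcal P_g$, the optimal paths from $b_1,\dots,b_q,b_q+1$ are $m$ disjoint paths in $m$ rows. So they run horizontally from column $u$ onwards, and the rows survive from $g$. Conversely, survival implies that $(u,\l)$ has colour $\l$ and value $g_\l$.

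Let $\mathcal Q_g$ be the set of weights in the $K$ columns from $b_1$ to $b_q$ which produce the required colours from these terminal values. It has positive measure: take small weights, except for a sufficiently large one at each vertex $(b_{m-j},j+1)$. Let $|\omega_\l|$ be the sum of row $\l$ over these columns. By \eqref{e:V} and \eqref{e:pi}, $V(b,\rho)=\Delta(\rho)\big(\prod_\l\rho_\l\big)^KU(\rho)$, where
$$U(\rho)=\int\frac{\det(e^{\rho_ig_j})}{\Delta(\rho)}\,Q_g(\rho)\,dg,\qquad Q_g(\rho)=\int_{\mathcal Q_g}e^{-\sum_\l\rho_\l(g_\l+|\omega_\l|)}\,d\omega.$$
By \eqref{e:pi}, $U$ is the Laplace transform of a positive measure, so it is log-convex.

\begin{lemma}
$Q_g$ is a symmetric function of $\rho$, and hence so is $U$.
\end{lemma}

\begin{proof}
Fix $\l<m$. Colour $\l+1$ must reach row $1$, so row $\l$ has a jump in the block. Let $y_0$ be its rightmost jump. Row $\l+1$ has no jump in columns $y\ge y_0$, for otherwise colour $\l+1$ would disappear before reaching row $\l$. Therefore
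$$\alpha:=G_\l(y_0+1)=g_\l+\sum_{y_0<y<u}\omega_\l(y),\qquad G_{\l+1}(y_0)=g_{\l+1}+\sum_{y_0\le y<u}\omega_{\l+1}(y).$$
Replace the variable $\omega_{\l+1}(y_0)$ by the overshoot $G_{\l+1}(y_0)-\alpha$, which ranges over $(0,\infty)$. Let $\tilde\omega$ be the resulting block in rows $\l,\l+1$ and columns $b_1,\dots,y_0$. Fix $y_0$ and all other weights. The two rows contribute
$$(\rho_\l+\rho_{\l+1})\alpha+\rho_\l|\tilde\omega_\l|+\rho_{\l+1}|\tilde\omega_{\l+1}|$$
to the sum in the exponent.

Let $P(y,z)=\tilde\omega[(y,\l)\to(z,\l+1)]$. For $y\le y_0$, the value $G_\l(y)$ is the maximum of $P(y,y_0)+\alpha$, which gives colour $\l+1$, and of the numbers $P(y,z)+G_{\l+2}(z)$ with $z<y_0$, which give the colour of $(z,\l+2)$. So membership of $\mathcal Q_g$ depends on $\tilde\omega$ only through $P$. By the last statement in (I6), the integral over $\tilde\omega$ is symmetric in $\rho_\l$ and $\rho_{\l+1}$.
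\end{proof}

It follows that $\theta\mapsto U(\rho(\theta))$ is even and log-convex, hence nondecreasing for $\theta\ge0$. Put
$$u_b(\theta)=2^{-mK}U(\rho(\theta))\prod_{i<j}(b_j-b_i)^{-1/2}.$$
We have $\Delta(\rho(\theta))=C\theta^{q(q+1)/2}$ and $\prod_\l(2\rho(\theta)_\l)^K=e^{O(K\theta^2)}$. This gives $v_r\asymp u_b(r^{-1/3})h_r$.

For the last claim, note that $V$ is homogeneous in $\rho$. So we may rescale $\rho$ to have mean $\frac12$. It is then majorised by $\rho(r^{-1/3})$, and a symmetric convex function is monotone under majorisation. Hence $U(\rho)\le U(\rho(r^{-1/3}))$. The other two factors of $V$ are at most constant multiples of their values at $\rho(r^{-1/3})$. \qed

\subsection{Proof of Proposition \ref{p:v}}
We prove the proposition together with a localised version, needed in Section \ref{s:glue}. Place $m$ rows of rates $\rho(r^{-1/3})$ on top of row $r-1$, over the columns $I=[r-Ww,u]$ with $u=r+Ww$. Give them terminal values $g$ in column $u$. Let $E(g)$ be the event that
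\begin{itemize}
\item $X\le t$, and the restriction of $G_1$ to $I$ is $t$-tame;
\item every subinterval of $I$ in these rows has centred weight at most $r^{1/3}/\eta$ in absolute value;
\item for each $i$, the optimal paths from $(b_i,0)$ and $(b_i+1,0)$ reach column $u$ in different rows.
\end{itemize}
Let $\mathcal W$ be the set of $g$ with $g_1=0$ and $\eta\le r^{-1/3}(g_\l-g_{\l+1})\le1/\eta$ for all $\l$.

\begin{lemma}\label{l:loc}
Let $S\subset[-Aw,Aw]$. Given $\e$, there are $t$, $\eta$ and $W>C_1(2t+1)+A+1$ such that
$$v_r\le r^{-q/3}\int_{\mathcal W}\P(E(g))\,dg+\e\Lambda(r)h_r.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:v} and Lemma \ref{l:loc}]
Place $m$ infinite rows of these rates on top of row $r-1$, and normalise $B^j(r)=0$. By (I5), formula \eqref{e:V} holds with the colours of the sources computed from $T_rB^j$. Let $f_g=\max_j(B^j+g_j)$. A source has the same colour as its exit for $f_g$, so $\mathcal P_g\subset D_r(f_g)$.

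Let $\Theta\ge1$ be the least number such that $\Theta(r^{1/3}+|y|r^{-1/3})$ bounds, for all $y$, every $|B^j(r+y)+2y|$ and the absolute centred weight of every row between columns $r$ and $r+y$. It is independent of $X$, and it has an exponential tail by \eqref{e:rw}. Every $f_g$ is $C\Theta$-tame.

Suppose that $X+\Theta\in[s,s+1)$ and that $\mathcal P_g$ holds. Every colour then occurs at an exit within $Csw$ of $r$, which forces $|g|\le Cs^2r^{1/3}$. By Corollary \ref{c:T}, this case contributes at most $Cs^Ce^{-cs}\Lambda(r)h_r$ to $v_r$. The case $X+\Theta>2\log^2r$ contributes a negligible amount by Cauchy--Schwarz, since the product defining $V$ is bounded in $L^2$. Summing over $s$ proves Proposition \ref{p:v}.

For the lemma, keep only the part $X+\Theta\le s$ with $s$ large. Set $t=Cs$ and choose $W$ as stated, so that all exits lie inside $I$. The $m$ disjoint optimal paths fill column $u$. Hence $(u,\l)$ has colour $\l$, and $G_\l(u)-g_\l$ depends on the weights only. Use $G_\l(u)-G_1(u)$ as the new variables of integration. Their spacings are positive. They are at most $Cr^{1/3}$, because a path starting in $I$ prefers row $m$ to row $1$. For small $\eta$, the event $E$ holds with these terminal values. Finally, the part where some spacing is below $\eta r^{1/3}$ has volume at most $C\eta r^{q/3}$. By Corollary \ref{c:T} it contributes at most $C\eta\Lambda(r)h_r$.
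\end{proof}

\section{Comparison with independent rows}\label{s:up}
We first show that, seen from a window, a strip looks like finitely many rows. Let $r/4\le N\le r$. Call the columns $z$ with $|z-N|\le Ww$ \emph{targets}, and apply (I6) with $z_+=N+Ww$. For $W_1\ge1$ put
$$u=W_1w,\qquad I=[-u,u],\qquad u_1=u+w.$$
Call $\lambda_\l(y+1)-\lambda_{\l+1}(y)$ the \emph{$\l$th gap} at $y$.

\begin{lemma}\label{l:rsk}
Given $W,W_1,\e$, there are $L>m$ and $0<\delta'\le\delta<\frac12$ such that the following hold with probability at least $1-\e$. Here $u'=u+\delta w$.
\begin{enumerate}
\item[(a)] For $y\in I$ and a target $z$, every path in $\omega$ from $(y,1)$ to $(z,N)$ of weight at least $T_N(y,z)-r^{1/3}$ reaches column $u_1$ in one of the first $L$ rows.
\item[(b)] For the first $L$ rows with arbitrary terminal values in column $u_1$, we have $G_\l(y+1)\ge G_{\l+1}(y)+\delta r^{1/3}$ for all $\l<L$ and $y\in[u,u']$.
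\item[(c)] On $[-u_1,u_1]$ the first $L$ gaps are at least $\delta r^{1/3}$. The functions $r^{-1/3}(\lambda_\l(y)-2N-2(z_+-y))$, $\l\le L+1$, are bounded by $1/\delta$, and vary by at most $\delta/100L$ over any $\delta'w$ columns.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi(y)=\omega[(y,1)\to(u_1,L)]$. A path violating (a) meets the optimal path for $\Pi(-u_1)$. Exchanging their ends gives
$$\Pi(-u_1)-\Pi(y)\le T_N(-u_1,z)-T_N(y,z)+r^{1/3}.$$
Also $\Pi(y)\le\Pi(-u)-\lambda_1(-u)+\lambda_1(y)$. So by (I2), if (a) fails, then $r^{-1/3}(\Pi(-u_1)-\Pi(-u)-2w)$ is bounded above by a tight variable that does not depend on $L$. By (I7), its limit in law is of order $\sqrt L$ for large $L$. This gives (a).

For (b), the recursion \eqref{e:rec} and the monotonicity of $G_\l$ in $\l$ show that, for every $k\le w/2$,
$$G_\l(y+1)-G_{\l+1}(y)\ge\sum_{y<y'<y+k}\omega_\l(y')-\omega[(y,\l+1)\to(y+k-1,L)].$$
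After rescaling, the maximum of the right side over $k$ converges in law, uniformly in $y$, to a continuous functional of the Airy lines. At a fixed point this functional is almost surely positive. For independent Brownian motions this follows from scaling and Blumenthal's law, and it transfers by absolute continuity. This gives (b). Part (c) follows directly from (I7).
\end{proof}

By (I6), suppose we condition on everything except the first $L$ lines strictly between two columns. The corresponding rows of $\omega$ are then independent \emph{bridges}, conditioned on interlacing. Here a bridge is a row of i.i.d.\ exponentials conditioned on its sum.

\begin{proof}[Proof of Proposition \ref{p:up}]
We may assume that $f$ is finite only within $2(W+A)w$ of $2r$. Put $f_1=T_{r,2r}f$, so that $D_{2r}(f)\subset D_r(f_1)$. For an event $\mathcal B$ determined by the rows in $[r,2r)$, Corollary \ref{c:T}, Lemma \ref{l:tame} and Cauchy--Schwarz give
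$$\P(D_{2r}(f),\mathcal B,X\ge s)\le Ce^{-cs}\P(\mathcal B)^{1/2}\Lambda(r)h_r.$$
Choose a large $t$, then $W_1>C_1(2t+1)+A+1$, and apply Lemma \ref{l:rsk} to the rows in $[r,2r)$. We count columns from $r$. At a total cost of $\e\Lambda(r)h_r$, we may assume that $X\le t$, that $f_1$ is $t$-tame, and that (a)--(c) hold.

Consider the first $L$ rows of $\omega$, with the true optimal values for $f$ as terminal values in column $u_1$. By (a), $G_1=f_1$ on $I$, and by Lemma \ref{l:reg}(i) all exits in row $r$ lie inside $I$. Optimal paths from $b_i$ and $b_i+1$ cannot meet, since their endpoints are unique and different. So the following event $E$ occurs: $X\le t$, property (b) holds, $G_1$ is $t$-tame on $I$, and the optimal paths through $I$ from $b_i$ and $b_i+1$ reach column $u$ in different rows, for each $i$.

Condition on the lines outside the block $\l\le L$, $|y|<u_1$. This fixes the terminal values. If the conditioning is compatible with (c), then by Donsker's theorem independent bridges interlace with probability at least $c$. Put $\rho_\l=\frac12-\frac{\l}{10L}r^{-1/3}$. By the local limit theorem, the bridges restricted to $[-u,u_1)$ have bounded density with respect to independent rows of rates $\rho_\l$. So it suffices to show that $\P(E)\le Cv_r$ for such independent rows, with arbitrary fixed terminal values.

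Let $g_\l=G_\l(u')+\sum_{u\le y<u'}\omega_\l(y)$. Given $G(u')$, these variables are independent and have densities at most $Cr^{-1/3}$. They are also independent of the weights in $[-u,u)$ and of the rows below $r$. On $E$ we have $g=G(u)$, and the spacings of $g$ are at least $\delta r^{1/3}$.

Now keep the $L$ rows on $[-u,u)$, and extend them in both directions by fresh weights of the same rates. Define $B^j$ as in (I5) and $f_g=\max_j(B^j+g_j)$. Require that all fresh partial sums of length $k$, counted from $\pm u$, lie within $\delta''(r^{1/3}+kr^{-1/3})$ of their means, where $\delta''$ is small in terms of $\delta$ and $L$. This event is independent of $E$ and has probability at least $c$.

If both events occur, the rows survive from $g$. Hence $f_g=G_1$ on $I$, and $(u,\l)$ has colour $\l$. Moreover $f_g$ is $(t+1)$-tame on the whole line, so the exits for $f_g$ still lie inside $I$. Therefore $c\,\P(E)$ is at most the probability that $b_i$ and $b_i+1$ have different colours for each $i$, where colours are computed from $\tilde B^j=T_rB^j$.

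Let these colours be $j_i>j'_i$, so that $j'_i\ge j_{i+1}$, and set $j_{q+1}=j'_q$. Given $\tilde B$, each $g_{j_i}-g_{j'_i}$ must lie in an interval of length
$$\nabla\tilde B^{j_i}(b_i)-\nabla\tilde B^{j'_i}(b_i)\le\nabla\tilde B^{j_i}(b_i)-\nabla\tilde B^{j_{i+1}}(b_i).$$
Integrate over $g_{j_1},\dots,g_{j_q}$ in this order and use (I5). The probability is at most $Cr^{-q/3}\sum_JV(b,(\rho_j)_{j\in J})$, where $J$ runs over the sets of $m$ colours. By Proposition \ref{p:exact} this is at most $Cv_r$.
\end{proof}

\section{Branching near the endpoint}\label{s:star}
In this section we prove Proposition \ref{p:star}. The $B^j$ have rates $\rho(r^{-1/3})$. We first show that their geodesics can be steered to prescribed places. Put $\bar B^j(z)=N^{-1/3}\big(B^j(N+zN^{2/3})+2zN^{2/3}\big)$.

\begin{lemma}\label{l:steer}
There is $t_0$ with the following property. Given $H\ge1$ and $\delta\in(0,1)$, let $N\le2r$ be large and let $H\ge z_1>\dots>z_m\ge-H$. Then with probability at least $c(N/r)^{\gamma'}$,
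$$\bar B^j(z)<\bar B^j(z_j)+t_0|z|-H\qquad\text{for all $j$ and all }|z-z_j|\ge\delta.$$
\end{lemma}

\begin{proof}
Cut the columns at $z=\pm2H$. We impose an independent condition on each of the three parts.

On the right, require survival from spacings $N^{1/3}$. By \eqref{e:pi} this has probability of order $(N/r)^{\gamma'}$. Require also that for every $k$ the first $k$ weights of row $1$ sum to at least $2k-t_0(N^{1/3}+kN^{-1/3})$. This fails for some $k\in[iN^{2/3},(i+1)N^{2/3}]$ with probability at most $Ce^{-ct_0(1+i)}$. Apply the Markov property at the end of that interval, then \eqref{e:pi} and Cauchy--Schwarz. The probability of such a failure together with survival is at most $C(1+i)^Ce^{-ct_0(1+i)}(N/r)^{\gamma'}$. For large $t_0$ these terms sum to at most half of the survival probability.

On the left, require that for every $k$ the passage time across the nearest $k$ columns is at most $2k+t_0(N^{1/3}+kN^{-1/3})$. By \eqref{e:rw} this has probability at least $\frac12$.

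In the middle, require that the rescaled centred partial sums of row $j$ stay within $1$ of $H'|z-z_j|$ plus a constant. For any fixed $H'$ this has probability at least $c$.

In the middle, row $j$ has everywhere the largest slope among rows $1,\dots,j$. By survival, a path gains at most $mN^{1/3}$ by postponing its jumps to the right part. So in the middle $\bar B^j(z)-\bar B^j(z_j)=-H'|z-z_j|+O(1)$. Beyond either end, $\bar B^j$ increases by at most $t_0$ times one plus the distance. Now take $H'$ large.
\end{proof}

\begin{lemma}\label{l:p}
For $d_0\le d\le r$, let $p$ be the probability that the $m$ functions $T_d(0,\cdot)+B^j$ have different maximisers. Then $p\asymp(d/r)^{\gamma'}$.
\end{lemma}

\begin{proof}
For the lower bound apply Lemma \ref{l:steer} with $N=d$, $z_j=-j$ and $\delta=\frac13$. By Lemma \ref{l:reg}(iii) at level $d$, for large $H$ the event that $\bar T_0(z)+t_0|z|\le\bar T_0(z_j)+H$ for all $z$ and $j$ has probability at least $\frac12$. It is independent of the $B^j$. On both events, the $j$th maximiser is within $\delta$ of $z_j$.

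For the upper bound, let $W\ge1$ be the least integer such that all maximisers lie in $I_W=[d-Wd^{2/3},d+Wd^{2/3}]$. Let $u$ be the right end of $I_W$. Let $O_W$ be one plus the largest absolute centred weight of a subinterval of $I_W$ in one of the $m$ rows.

Geodesics from the same point cannot meet again after separating. So the $m$ geodesics are disjoint in the $m$ rows, and the $j$th lies in row $j$ from column $u$ onwards. The $(\l+1)$th geodesic gains nothing by staying longer in row $\l$. It follows that the rows survive at column $u+1$ from spacings $CO_W$.

Moreover, if $W>1$, then for some $j$ the maximiser of $T_d(0,y)+\omega[(y,1)\to(u,j)]$ over $I_W$ lies outside $I_{W-1}$. By \eqref{e:far}, (I2) and a maximal inequality for $O_W$, this event has probability at most $Ce^{-c\sqrt W}$. Neither this event nor $O_W$ depends on the columns to the right of $u$. By \eqref{e:pi} and Cauchy--Schwarz,
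$$p\le\sum_WCe^{-c\sqrt W}r^{-\gamma'}\big(\E O_W^{6\gamma'}\big)^{1/2}\le C(d/r)^{\gamma'}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:star}]
For $r<d$ let $\cS^W_r$ be the sure event. Put $h^*_r=(1\wedge d/r)^{\gamma'}$ and $\Lambda^*(r)=1\vee\max_{r'\le r}\P(\cS^M_{r'})/h^*_{r'}$. If $m$ geodesics realising $\cS^W_r$ have $|z_l|\le M$, then $\cS^M_{r_l}$ occurs. So Lemma \ref{l:K} holds for $\cS^W_r$, with $\Lambda^*h^*$ in place of $\Lambda h$. For the upper bound it remains to bound $\Lambda^*$.

Let $r\ge d$, and let $X$ refer to level $2r$. At a cost of $\frac14\Lambda^*(2r)h^*_{2r}$ we may intersect $\cS^M_{2r}$ with $\{X\le s\}$. By Lemma \ref{l:reg}(ii), all geodesics with $|z_0|\le M+1$ then enter row $r$ in a window of constant size $W$. In particular $\cS^W_r$ occurs.

Condition on the rows below $r$. View the strip $[r,2r)$ upside down, with the profile $T_r(0,\cdot)$ restricted to this window. Apply Lemmas \ref{l:K} and \ref{l:Lam} with two points. The probability that there are two boundary points with coordinates in $[-M-1,M+1]$ and within $3\delta$ of each other is at most $C\delta^{3/2}$. For small $\delta$, excluding this costs another $\frac14\Lambda^*(2r)h^*_{2r}$.

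On the remaining event there are $z_1>\dots>z_m$ in $[-M-1,M+1]$ with the following property. All geodesics ending within $\delta$ of $z_j$ enter row $d$ in the same column, and these $m$ columns are different. Place independent $B^j$ on top of row $2r-1$. By Lemmas \ref{l:reg}(iii) and \ref{l:steer}, with conditional probability at least $c$ the exit for each $B^j$ is within $\delta$ of $z_j$. Since $(T_{d,2r}B^j)_j$ has increments with the same law as $(B^j)_j$, we conclude that
$$\P(\cS^M_{2r})\le Cp+\tfrac12\Lambda^*(2r)h^*_{2r}.$$
By Lemma \ref{l:p}, $\Lambda^*$ is bounded.

For the lower bound place the $B^j$ on top of row $r-1$. They are all $t$-tame with probability at least $1-Ce^{-ct}$, independently of the rows below. Lemma \ref{l:reg}(i) and the upper bound give $p\le\P(\cS^{W_0}_r)+\sum_{W\ge W_0}CW^Ce^{-cW}h^*_r$. Take $W_0$ large and use Lemma \ref{l:p}.
\end{proof}

\section{Forcing geodesics to stay apart}\label{s:glue}
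It remains to prove Proposition \ref{p:glue}. Let $r'=r/2$ and $a=\e_0r$, where $\e_0\le\frac14$ is a small constant chosen below. Divide the rows into the \emph{bottom} $[0,a)$, the \emph{middle} $[a,r')$, and the \emph{top}, from $r'$ upwards. Put $\psi=f^n_{r'}$. The \emph{label} of a column $z$ is the column in which the geodesic from $(z,r')$ to $\mathbf n$ enters row $r$. We need the exits of $b_i$ and $b_i+1$ in row $r'$ to have different labels.

\subsection{Favourable environments}
There are constants $W,W_1,t_1$, not depending on $\e_0$, such that the following event has probability at least $c\sigma$:
\begin{quote}
The profile $\psi$ is $t_1$-tame. There are $m$ points of row $a$, within $W_1w$ of column $a$, whose geodesics enter row $r'$ within $(W-1)w$ of column $r'$, in columns with different labels.
\end{quote}
For $n\ge2r$, use Lemma \ref{l:tame}, and (I3) for $m$ widely spaced points. For $n<2r$, apply Proposition \ref{p:star} to the rotated environment, taken down to row $a$ and down to row $r'$. Its upper bound allows us to assume that $X$ is bounded in both cases. Parts (ii) and (iii) of Lemma \ref{l:reg} then give $W$ and $t_1$.

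This event implies that $m$ labels occur within $Ww$ of $r'$. That is an event of the top alone, of probability at most $C\sigma$. So we may add any requirement on the middle whose conditional probability given the top is close enough to $1$.

Let $\psi^-$ be the restriction of $\psi$ to $|z-r'|\le Ww$. Apply Lemma \ref{l:rsk} to the middle, counting columns from $a$, and add its conclusions (a)--(c). Let $G_\l$ be the optimal values in the whole array $\omega$ for the profile $\psi^-$. Define the \emph{cost} $\kappa_\l=\lambda_\l-G_\l$. Then \eqref{e:rec} becomes
\begin{equation}\label{e:cost}
\kappa_\l(y)=\min\{\kappa_\l(y+1),\ \kappa_{\l+1}(y)+(\text{the $\l$th gap at }y)\}.
\end{equation}
We have $\kappa_1-(\lambda_1-\lambda_\l)\le\kappa_\l\le\kappa_1$, since $G_\l\le G_1$ and every path from row $1$ visits row $\l$. So by (I2) and Lemma \ref{l:tame} we may add two more requirements, for a large constant $H>2/\delta$. First, the values of $\kappa_1,\dots,\kappa_{L+1}$ on $[-u_1,u_1]$ lie in an interval of length $\bar H=Hr^{1/3}$. Second,
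\begin{equation}\label{e:macro}
G_1(y)-G_1(0)+2y\le\bar H(1+|y|/w)\qquad\text{for all }y.
\end{equation}
Call the resulting event $\cE$. It has probability at least $c\sigma$, and lies inside an event of the top of probability at most $C\sigma$. Hence the tops with $\P(\cE\mid\text{top})\ge c'$ have probability at least $c'\sigma$. From now on we fix such a top.

\subsection{Resampling the lines}
Let $D^-$ be the following event. For the profile $\psi^-$, the exits of all sources are within $(W-1)w$ of $r'$, and the exits of $b_i$ and $b_i+1$ have different labels for each $i$.

\begin{lemma}\label{l:minus}
If $\e_0$ is small enough and then $R_0$ is large enough, $\P(D^-)\ge ch_r$.
\end{lemma}

\begin{proof}
For large $R_0$ we have $S\subset[0,a^{2/3}]$. Then $v_a\ge ch_a$, by the hypothesis $u_b(0)\ge c_0$ and Proposition \ref{p:exact}. Lemma \ref{l:loc} at level $a$ gives
\begin{equation}\label{e:bottom}
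a^{-q/3}\int_{\mathcal W}\P(E(g))\,dg\ge ch_a\ge ch_r.
\end{equation}
Its constants $t,\eta$ do not depend on $\e_0$. Its window $I_a$ is centred at $0$ and has length $O(a^{2/3})$.

Let $\cF$ be generated by the lines outside the block $\l\le L$, $-u_1<y<u'$. The event $\{\P(\cE\mid\cF)>0\}$ has probability at least $c'$. On it there is a configuration in $\cE$ compatible with $\cF$, which we call the \emph{witness}. We shall prove that $\P(D^-\mid\cF)\ge ch_r$ on this event. Write $\bar\delta=\delta r^{1/3}$.

The witness has $m$ optimal paths from $I$ to targets with different labels. They are disjoint, and by (a) and (b) they cross $[u,u']$ horizontally, in rows $\l_1<\dots<\l_m\le L$. They have two margins.
\begin{itemize}
\item Leaving row $\l_i$ in a column of $[u,u']$ loses at least $\bar\delta$. This follows from (b), because by (a) a path losing less than $r^{1/3}$ stays in the first $L$ rows up to column $u_1$.
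\item We have $\kappa_\l(u)\ge\kappa_{\l_i}(u)+\bar\delta$ for $\l<\l_i$. Indeed, the $i$th path leaves row $\l$ to the left of $u$, and pays at least one gap before reaching row $\l_i$.
\end{itemize}

We now prescribe new lines, from right to left. By \eqref{e:cost}, the new costs stay in the same interval of length $\bar H$. So no jump crosses a gap larger than $\bar H$, and we call such a gap \emph{wide}. Except for the first $m$ lines on $I_a$, all $L$ lines are required to stay in narrow tubes around piecewise linear curves. The curves have slopes $-2+O(r^{-1/3})$, with a constant that does not depend on $\e_0$. The width of the tubes may depend on $\e_0$.

\emph{Opening.} Within $\delta'w$ columns of $u'$, increase all $L$ gaps linearly until they are wide. Keep them wide unless stated otherwise. By (c), the new gaps on $[u,u']$ are at least those of the witness minus $\bar\delta/10L$. So no cost drops more than $\bar\delta/10$ below its value in the witness. By the first margin, each row $\l_i$ keeps its cost and its target.

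\emph{Sorting.} This takes place between $u$ and $w/2$. For $i=1,\dots,m$ in turn, and for $\l=\l_i-1,\dots,i$ in turn, let the $\l$th gap dip to about $\bar\delta/4L$ and become wide again. By the second margin and \eqref{e:cost}, each dip causes a jump, which passes the $i$th target from row $\l+1$ to row $\l$. Afterwards row $i$ leads to the $i$th target, and $\kappa_i-\kappa_{i+1}\ge\bar\delta/2$ for $i<m$.

\emph{Tying.} Let $g\in\mathcal W$. Between $w/2$ and the right end of $I_a$, decrease the $\l$th gap linearly to $\kappa_\l-\kappa_{\l+1}+g_\l-g_{\l+1}$, for each $\l<m$. If the tubes are much narrower than $\eta a^{1/3}$, no jump occurs. At the right end of $I_a$ the vector $(G_1,\dots,G_m)$ then equals $g$ plus a constant. On $I_a$, allow the first $m$ rows to be any rows satisfying the second condition in $E(g)$. For small $\e_0$ their fluctuations are much smaller than $\bar\delta$, so the lines interlace and the $m$th gap stays wide.

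\emph{Closing.} Keep the $m$th gap wide down to column $-w/2$. Then bring the lines to their given values at $-u_1$, preserving their order and staying above $\lambda_{L+1}$. This is possible by (c).

Suppose that the bottom and the first $m$ rows on $I_a$ satisfy $E(g)$. We check that the new profile $G_1$ is $(t+1)$-tame at level $a$. It is $t$-tame on $I_a$. At distance $k$ from $I_a$, with $|y|\le w/2$, the tube conditions show that $G_1(y)+2y$ exceeds its value at the nearest end of $I_a$ by at most $a^{1/3}+Ckr^{-1/3}$. For $|y|>w/2$ use \eqref{e:macro}, noting that the new $G_1$ differs from that of the witness by at most $Cr^{1/3}$ everywhere. Both bounds suffice for small $\e_0$, because $a^{-1/3}=\e_0^{-1/3}r^{-1/3}$.

By Lemma \ref{l:reg}(i), the exits in row $a$ lie inside $I_a$. By $E(g)$, the paths from $b_i$ and $b_i+1$ leave $I_a$ in different rows among the first $m$. These rows lead to targets with different labels, so $D^-$ occurs.

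It remains to bound the probability, which we first do for independent bridges. Opening and sorting have probability at least $c$ by Donsker's theorem. Given them, consider $g$ together with the first $m$ rows on $I_a$. By the local limit theorem, on the allowed set this pair has density at least $ca^{-q/3}$ with respect to the product of $dg$ and the law of the rows in Lemma \ref{l:loc}. Given this pair too, the remaining tube conditions have probability at least $c$. All these configurations interlace, so conditioning on interlacing can only increase their probability. Now \eqref{e:bottom} completes the proof.
\end{proof}

\subsection{A barrier, and the proof of Proposition \ref{p:glue}}
Finally we replace $\psi^-$ by $\psi$. By Lemmas \ref{l:K}, \ref{l:Lam} and \ref{l:minus}, we may intersect $D^-$ with the event that $X$ is bounded at level $r'$, and keep probability $ch_r$. By Lemma \ref{l:reg}(i) there is then a constant $W'>W$ such that no column farther than $W'w$ from $r'$ does better than $x+r'$, for any source $x$.

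Let $r''=r'-\theta r$ with $\theta$ small. By Lemma \ref{l:reg}(ii), the exits in row $r''$ lie in a bounded window. So Lemma \ref{l:K} also applies at level $r''$, conditionally on the thin strip $[r'',r')$, with constants that do not depend on $\theta$. We may therefore assume that $X$ is bounded at level $r''$, and we may exclude any event of the thin strip of small enough probability. In particular, assume that the geodesic from $x+r''$ to $x+r'$ across the strip has centred weight at least $-r^{1/3}$, for each source $x$.

By Lemma \ref{l:reg}(iii) and the tameness of $\psi$, there is $H'$, not depending on $\theta$, with the following property. Consider a path from $x$ that enters row $r'$ within $W'w$ of $r'$. If its centred weight in the thin strip is below $-H'r^{1/3}$, then it does worse than the geodesic to $x+r'$. Now take $\theta$ small. By (I1), (I2) and a union bound over segments, we may assume the following. Every crossing of the thin strip that ends in this range and has centred weight at least $-H'r^{1/3}$ stays within $w/3$ of the diagonal through its endpoint.

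Let $\mathcal R$ consist of the two parallelograms
$$\{(s+zw,s):\ r''\le s<r',\ W-\tfrac12\le|z|\le W'+\tfrac12\}.$$
We have obtained an event of probability at least $ch_r$ on which three things hold. The event $D^-$ occurs. The optimal paths for $\psi^-$ avoid $\mathcal R$. Any path that beats them for $\psi$ crosses $\mathcal R$ from bottom to top, with centred weight at least $-H'r^{1/3}$ there. All three remain true if weights in $\mathcal R$ are lowered.

Let $\mathcal B$ be the event that $\mathcal R$ has no such crossing. It is decreasing, and $\P(\mathcal B)\ge c$ by (I4). By the Harris inequality and Strassen's theorem, the law conditioned on $\mathcal B$ can be obtained from the unconditioned law by lowering weights in $\mathcal R$. After this lowering, the exits for $\psi$ are the exits for $\psi^-$. Hence
$$\P(D_r(f^n_r)\mid\text{top})\ge\P(\mathcal B)\,\P(D_r(f^n_r)\mid\mathcal B,\text{top})\ge ch_r.$$
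The tops under consideration have probability at least $c'\sigma$, so $\P(D_r(f^n_r))\ge c\sigma h_r$. \qed

\end{document}
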